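\documentclass[11pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\sH}{\mathsf{H}}\newcommand{\sU}{\mathsf{U}}\newcommand{\sE}{\mathsf{E}}
\newcommand{\sZ}{\mathsf{Z}}\newcommand{\one}{\mathbf{1}}\newcommand{\bt}{\mathbf{t}}
\newcommand{\hG}{\widehat{\Gamma}}\newcommand{\ri}{\mathrm{i}}\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}\newcommand{\pt}{\mathrm{pt}}\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\age}{age}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
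\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{A higher-genus quantum McKay correspondence for rational blow-downs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantum McKay correspondence in which a $\Q$-Gorenstein smoothing takes the place of the crepant resolution. Let $Y$ be obtained from a projective orbifold surface $X$ by smoothing Wahl singularities. We show that the Gromov--Witten invariants of $Y$, in all genera and with arbitrary descendents of classes of positive degree, arise from the orbifold potential of $X$ by a Gaussian transform followed by analytic continuation to a single point. The covariance and the point are both given in closed form by the $\hG$-class of the singularities.
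\end{abstract}
\maketitle

\section{Introduction}

\subsection{Smoothings and Gromov--Witten theory}
A surface with quotient singularities can be made smooth by passing to its canonical stack, by resolving it, or by deforming it. The quantum McKay correspondence \cite{BG} compares the first two operations for Kleinian singularities. It is proved in type A in \cite{CCIT1,BCR} and in type D in \cite{Hu}. Brini and Ma \cite{BM} recently extended the type D case to all genera and showed that it is governed by Iritani's $\hG$-class \cite{Ir}. For Kleinian singularities the third operation gives nothing new, since the smoothing is deformation equivalent to the resolution.

A non-Gorenstein quotient singularity has no crepant resolution, but it may have a smoothing which preserves the canonical class. The basic examples are the \emph{Wahl singularities}
\begin{equation}\label{eq:wahl}
\tfrac{1}{n^2}(a,b),\qquad a+b=n,\quad a,b\geq1,\quad \gcd(a,b)=1 .
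\end{equation}
Every smoothing of a quotient surface singularity comes, after base change, from smoothing Wahl singularities on a partial resolution \cite{KSB,BC}. In topology this smoothing is the rational blow-down, whose effect on Seiberg--Witten invariants was found in \cite{FS,Pa}.

Its effect on orbifold Gromov--Witten theory is not covered by deformation invariance. The smooth stack does not deform to the smoothing, and the rank of Chen--Ruan cohomology drops by $n^2-1$. For del Pezzo surfaces, the conjectures of \cite{ACC,OP} predict how genus-zero quantum periods behave in such families. Transition formulas are known for some Gorenstein degenerations \cite{AB,LR,IX}. We are not aware of an earlier general formula for Wahl singularities, even in genus zero.

\subsection{Main results}
Let $X$ be a projective surface with quotient singularities. Let $Y$ be the general fibre of a projective deformation which is a $\Q$-Gorenstein smoothing at some Wahl points and is locally trivial elsewhere. Write $\cX$, $\cY$ for the canonical stacks. To lighten the notation we describe the case of one smoothed point.

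Let $\sH=\bigoplus_f\sH_f$ be the span of its twisted sectors, graded by age, so that $H^*_{\rm CR}(\cX)=H^*_{\rm CR}(\cY)\oplus\sH$. Let $\hG_f\in\sH_f$ be the components of the $\hG$-class, and put
\begin{equation}\label{eq:Delta}
\Delta=\sum_{f=\frac1n,\dots,\frac{n-1}{n}}\frac{\partial_{\hG_f}\,\partial_{\hG_{1-f}}}{(\hG_f,\hG_{2-f})}\,.
\end{equation}
We write $\sZ$ for total descendent potentials and $\varepsilon$ for the genus parameter.

\begin{mainthm}[Quantum McKay correspondence for smoothings, $=$ Theorem~\ref{thm:main}]\label{thm:A}
Let $\bt$ range over descendents of classes of positive degree in $H^*_{\rm CR}(\cY)$. Then
\[
\log\sZ_{\cY}(\bt)=\log\big(\re^{\varepsilon^2\Delta/2}\,\sZ_{\cX}\big)(\bt+\vartheta\,\hG_1)\Big|_{\vartheta=1},
\]
up to the term of degree zero without insertions. Each remaining coefficient on the right converges near $\vartheta=0$ and extends holomorphically to a neighbourhood of $[0,1]$.
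\end{mainthm}

No torus action, semisimplicity or positivity is assumed. The theorem applies to surfaces of general type as well as to the Markov planes $\PP(n_1^2,n_2^2,n_3^2)$, each of which therefore computes the invariants of $\PP^2$ (Corollary~\ref{cor:markov}). The proof also describes how the orbifold invariants depend on the twisted sectors of age one.

\begin{mainthm}[Finite generation, $=$ Theorem~\ref{thm:fg}]\label{thm:B}
There are finitely many convergent series in $x\in\sH_1$, depending only on $(a,b)$, with the following property. For every $X$, each coefficient of $\log\sZ_\cX(\bt+x)$, other than the one omitted above, is a polynomial in these series. They are rational expressions in exponentials and Lauricella functions.
\end{mainthm}

The proof has three steps. First, $\cX$ and $\cY$ degenerate to surfaces which differ in a single component: $\PP(a,b,n^2)$ for $\cX$, and $\PP(a,b,1)$ for $\cY$. A dimension count shows that this component enters, in every genus, only through finitely many genus-zero numbers. Second, the mirrors of the two planes differ by a mutation once the $n$ zeros of a polynomial have collided. Third, the remaining mirror coordinates are twisted periods, as in \cite{BCR,BM}. The $\hG$-class turns out to be dual to the loop around the colliding zeros, and Hodge theory then controls the limit.

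We use several known ideas: weighted blow-ups of Wahl smoothings \cite{Ha}, mutations and their relation to deformations \cite{ACGK,Il}, the triangular relation between relative and absolute invariants \cite{MP,HLR,CDH}, and changes of polarisation at a conifold point \cite{ABK,CI}.

We do not treat descendents of the unit class, for which our dimension count fails. Nor do we treat higher dimensions, or the crepant resolution conjecture in type E.

\subsection{Organisation}
Section~\ref{sec:prel} fixes notation and states the results we quote. Section~\ref{sec:red} carries out the reduction to genus zero, and Section~\ref{sec:mirror} compares the two weighted projective planes. Section~\ref{sec:periods} studies the twisted periods. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prel}

\subsection{Wahl singularities and their caps}
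The singularity \eqref{eq:wahl} is $\{X_1X_2=X_3^n\}\subset\C^3/\frac1n(a,b,1)$. Its one-parameter $\Q$-Gorenstein smoothings are locally $X_1X_2=X_3^n+t^r$ with $r\geq1$, and the Milnor fibre is a rational homology ball \cite{KSB}. We use specialisation to identify the rational homology and cohomology of $X$ and $Y$. Curve classes are taken in $H_2(X;\Q)$.

The two \emph{caps} are the stacks $\PP=\PP(a,b,n^2)$ and $\PP'=\PP(a,b,1)$. Both contain $\cD=\PP(a,b)$. In $\PP$ it is the third coordinate line. In $\PP'$ it is the curve $X_1X_2=X_3^n$, parametrised by $(v_1^n,v_2^n,v_1v_2)$. In both cases the normal bundle is $N=\cO_\cD(n^2)$, and
\begin{equation}\label{eq:logK}
-(K+\cD)=\cD/n\quad\text{in rational cohomology}.
\end{equation}
We write $P_a,P_b$ for the coordinate points of $\cD$, whose stabilisers have orders $a$ and $b$. The third coordinate point of either cap is called the origin. The fans have rays
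\[
\PP:\ b_1=(-a,n),\ b_2=(b,n),\ b_3=(0,-1);\qquad \PP':\ b_1,\ b_2'=(1,-1),\ b_3 .
\]
In both fans, $P_a$ corresponds to the cone $(b_1,b_3)$.

\begin{lem}\label{lem:degen}
The stacks $\cX$ and $\cY$ have projective degenerations with smooth total spaces, whose special fibres are trees of smooth surfaces glued along copies of the curves $\cD$. The two special fibres coincide, except that each smoothed point contributes a leaf $\PP$ to the first and a leaf $\PP'$ to the second.
\end{lem}
\begin{proof}
Near a smoothed point use the local model $[((\C^3\setminus0)\times\C_e)/\C^\times]$. For $\cY$ take weights $(a,b,1,-n)$ and the function $e(X_1X_2-X_3^n)$. For $\cX$ take weights $(a,b,n^2,-n^2)$ and the function $ev_3$, where $v_3$ is the third coordinate. On coarse spaces these are weighted blow-ups of the versal smoothing and of the trivial family.

The zero fibre is the union of the cap $\{e=0\}$ and the total space of $N^{-1}$. Now pull both models back by $t\mapsto t^r$. This creates a transverse $A_{r-1}$ singularity along $\cD$, whose resolution inserts the same chain of $r-1$ copies of $\PP(N\oplus\cO)$ in both.
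\end{proof}

\subsection{Potentials and the $\hG$-class}
For a smooth proper stack $\mathcal Z$ we set $\sZ_{\mathcal Z}=\exp\sum_g\varepsilon^{2g-2}F_g$, where
\[
F_g(\bt)=\sum_{\beta,l}\frac{Q^\beta}{l!}\langle\bt(\psi),\dots,\bt(\psi)\rangle_{g,l,\beta},\qquad \bt(z)=\sum t^{\alpha,j}\phi_\alpha z^j .
\]
The $\psi$-classes are those of the coarse curve, and unstable terms are zero.

Let $g\neq1$ in the local group of \eqref{eq:wahl} have eigenvalues $\re^{2\pi\ri c_1}$ and $\re^{2\pi\ri c_2}$, with $0<c_1,c_2<1$. Then $\age g=c_1+c_2\in\frac1n\Z$ and $(\one_g,\one_{g^{-1}})=n^{-2}$. The part of the $\hG$-class lying in $\sH$ is
\[
\hG=\sum_{g\ne1}\Gamma(1-c_1)\Gamma(1-c_2)\,\one_g=\sum_f\hG_f .
\]
Put $\sigma_f=(\hG_f,\hG_{2-f})>0$. We show in Proposition~\ref{prop:gamma} that $\sigma_f=\sigma_{1+f}=\sigma_{1-f}$ for $0<f<1$.

The operator $\Delta$ acts on the primary variables $u\in\sH_{<1}$. For $x\in\sH_1$ we define
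\[
\sZ^\Delta(\bt,x)=\re^{\varepsilon^2\Delta/2}\,\sZ(\bt+x+u)\big|_{u=0}.
\]
By Wick's theorem, $\log\sZ^\Delta$ is a sum over connected graphs, whose edges join insertions of ages $f$ and $1-f$. By stability, each coefficient involves finitely many graphs. The genus-zero part $F_0^\Delta$ is the sum over trees. It satisfies $\partial_\bt F_0^\Delta=(\partial_\bt F_0)(\bt+x+u)$, where $u=\sum u_f$ is the unique formal solution of
\begin{equation}\label{eq:tree}
u_f=\sigma_f^{-1}\,(\partial_{\hG_{1-f}}F_0)(\bt+x+u)\;\hG_f .
\end{equation}

\subsection{The degeneration formula}
An \emph{end} consists of a component of the inertia stack of $\cD$, a basis element $\gamma$ of its cohomology, and a contact order $k>0$ congruent modulo $\Z$ to the age of $N$. On the untwisted component the basis is $\{1,\pt\}$. We attach a variable $p_e$ to each end $e$, and use these variables to form the generating series $\sZ_{\PP/\cD}$ and $\sZ_{\PP'/\cD}$ of disconnected relative invariants.

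We use the degeneration formula of \cite{AF}. It expresses the disconnected descendent invariants of the general fibre as finite sums of products of relative invariants of the components of the special fibre. The sums run over matching ends, with non-zero weights depending only on the ends. It applies to the trees of Lemma~\ref{lem:degen}, since their components can be grouped into two smooth stacks.

\subsection{The toric mirror theorem}\label{sec:toric}
We identify $m=(i,h)\in\Z^2$ with the monomial $\mu^iy^h$, and call $h$ its \emph{height}. For $c\in\Q$ let
\[
G(D,c)=(-z)^{\lfloor c\rfloor}\frac{\Gamma(c-D/z)}{\Gamma(\{c\}-D/z)},\qquad\text{so that}\qquad G(D,c+1)=(D-cz)\,G(D,c).
\]
Consider either cap, with rays $b_j$ and equivariant toric divisors $D_j$. For $c\in\Q^3$ put $k(c)=c_3$ on $\PP$, and $k(c)=c_2+c_3$ on $\PP'$. Define a linear map by
\[
[m]=\sum_c q^{-k(c)}\prod_{j=1}^3G(D_j,c_j)\;\one_{\sum\{c_j\}b_j},
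\]
where $c$ runs over the solutions of $\sum c_jb_j=m$ with some $c_j\in\Z_{\le0}$. Let $k(m)$ and $\{m\}$ be the values of $k(c)$ and $\sum\{c_j\}b_j$ for the expansion of $m$ in the cone containing it.

\begin{thm}[\cite{CCIT2}]\label{thm:mirror}
Let $t_m=s_mq^{k(m)}$, with finitely many formal variables $s_m$, and let $Q^\beta=q^{\cD\cdot\beta}$. Then $I=z\,[\exp(\sum t_m m/z)]$ has the form
\[
I=z+\bt(-z)+\sum_{\alpha,j}\frac{\partial F_0}{\partial t^{\alpha,j}}(\bt)\,\phi^\alpha z^{-j-1}.
\]
\end{thm}

\section{Reduction to genus zero}\label{sec:red}

Define the degree of an end $e$ by
\[
\deg e=1+k/n-\age_\cD-\deg_\C\gamma>0,
\]
where $\age_\cD$ is the age of $T\cD$. Let $\sE$ be the finite set of lattice points of height $h\geq0$ of the form
\[
c\,b_1+k\,b_3\quad(0<c\le1,\ k>0)\qquad\text{or}\qquad c\,b_2+k\,b_3\quad(0<c<1,\ k>0).
\]
A point $m\in\sE$ with $c<1$ determines the end with sector $\{m\}$ and contact order $k$, for which $\age_\cD=c$. A point with $c=1$ determines the untwisted end with $\gamma=\pt$ and contact order $k$. In both cases the degree is $1+k/n-c=1-h/n$. Untwisted ends with $\gamma=1$ have degree greater than one. Hence $\sE$ is the set of all ends of degree at most one.

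\begin{prop}\label{prop:cap}
There are polynomials $\cA'$ and $\cA(x)$ in $(p_m)_{m\in\sE}$, homogeneous of degree one for this grading, such that
\[
\sZ_{\PP'/\cD}=\re^{\cA'/\varepsilon^2},\qquad \sZ^\Delta_{\PP/\cD}(x)=\re^{\cA(x)/\varepsilon^2+C(x)} .
\]
Here the first series has no interior insertions and the second has insertions from $\sH$ only. The coefficients of $\cA(x)$, and $C(x)$, are power series in $x$.
\end{prop}
\begin{proof}
By \eqref{eq:logK} and the virtual dimension formula, a connected relative invariant of genus $g$, with interior insertions of ages $f_j$ and ends $e_i$, vanishes unless
\[
g-1+\sum_j(1-f_j)+\sum_i\deg e_i=0 .
\]
Add these equations over the vertices of a connected graph. Insertions of $x$ contribute $0$, and each edge contributes $(1-f)+f=1$. The total genus $g$ therefore satisfies $g-1+\sum\deg e_i=0$. Either $g=1$ and there are no ends, or $g=0$ and $\sum\deg e_i=1$.
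\end{proof}

Let $S$ be the set of smoothed points. When $|S|>1$, the operator $\Delta$ is the sum of the operators \eqref{eq:Delta}, and $x=(x_s)_{s\in S}$.

\begin{cor}\label{cor:univ}
Fix a genus, a class $\beta$, and descendents of classes of positive degree in $H^*_{\rm CR}(\cY)$. Assume that $\beta\neq0$ or that there is at least one insertion. Then there is a polynomial $R$ such that the corresponding coefficients of $\log\sZ^\Delta_\cX$ and $\log\sZ_\cY$ are
\[
R\big((\cA_s(x_s))_{s\in S}\big)\qquad\text{and}\qquad R\big((\cA'_s)_{s\in S}\big).
\]
\end{cor}
\begin{proof}
Apply the degeneration formula to Lemma~\ref{lem:degen}. Untwisted insertions are pulled back from $X$, so those of positive degree vanish on the caps. Twisted sectors at points outside $S$ do not meet the caps, while those at points of $S$ specialise to the origins of the caps.

Hence $\sZ_\cX$ and $\sZ_\cY$ are obtained by applying the same linear functional in the variables $p_e$ to the products of the respective cap series. For fixed $\beta$, only finitely many monomials in the $p_e$ contribute. The operator $\Delta$ acts only on the cap series. Now use Proposition~\ref{prop:cap} and take logarithms. The terms $C_s(x_s)$ affect only the excluded coefficient.
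\end{proof}

It remains to continue $\cA(x)$ analytically and to show that $\cA(\hG_1)=\cA'$.

\section{Mirror symmetry for the caps}\label{sec:mirror}

\subsection{The $I$-functions}
Call a lattice point \emph{inner} if it has height at most $n$ and lies in the interior of the cone $(b_1,b_2)$. For $0<h<n$ there are $h$ inner points of height $h$, namely those with $-ah/n<i<bh/n$. Consider
\begin{equation}\label{eq:W}
W=\frac qy+y^n(\mu^{-a}+\mu^b)+\sum_{m\ \text{inner or in}\ \sE}t_m\,m=\frac qy+\sum_{h=0}^ny^h\lambda_h(\mu).
\end{equation}
We write $\lambda=\lambda_n=\mu^{-a}P(\mu)$, where $P=1+\dots+\mu^n$. Let $I$ be the corresponding $I$-function of $\PP$.

Say that $W$ is \emph{mutable} if $(1+\mu)^h$ divides $\lambda_h$ for all $h$. Given $(t_m)_{m\in\sE}$, exactly one choice of the inner coefficients makes $W$ mutable. It has $P=(1+\mu)^n$, and we denote the resulting $\lambda_h$ by $\lambda_h^{\rm mut}$. For this choice, $W(\mu,y)=W'(\mu,(1+\mu)y)$, where
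\[
W'=\frac{q(1+\mu)}{y}+y^n\mu^{-a}+\sum_{h<n}y^h\frac{\lambda_h^{\rm mut}}{(1+\mu)^h}\,.
\]
The first three monomials are the rays of $\PP'$. Carry out the divisions by $(1+\mu)^h$ starting from the left or from the right, according to the side of the ray $b_1$ on which a point $m'$ lies. This shows that the coefficient of $m'$ is a linear combination of those $t_m$, $m\in\sE$, with $k(m)\geq k(m')$. So Theorem~\ref{thm:mirror} applies to the last sum, and defines an $I$-function $I'$ of $\PP'$.

Let $H_\out$ be the span of $[\cD]$, $\pt$ and the twisted sectors at $P_a$ and $P_b$. It is a subspace of the cohomology of both caps.

\begin{lem}\label{lem:shape}
Set $\deg z=1$, $\deg q=1+1/n$ and $\deg t_m=1-h/n$, and use the complex Chen--Ruan degree. Then $I$ and $I'$ are homogeneous of degree one. Non-equivariantly, their parts of non-negative degree in $z$ are
\[
z+x+u+\bt(-z)\qquad\text{and}\qquad z+\bt'(-z),
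\]
with $x\in\sH_1$, $u\in\sH_{<1}$, and $\bt,\bt'$ valued in $H_\out[z]$.
\end{lem}
\begin{proof}
Without its power of $q$, the term of $[m]$ indexed by $c$ has degree $\sum c_j$. Comparing heights gives $\sum c_j=h/n+(1+1/n)k(c)$, so $[m]$ has degree $h/n$.

A term in $\sH$ has $c_3\in\Z_{\leq0}$, so it carries a non-negative power of $q$ when written in the variables $t_m$. Hence $z^j\one_g$ occurs only if $j+\age g\le1$.

The component along the unit is $z$ times the constant term of $\re^{W/z}$, respectively $\re^{W'/z}$. This is $z+O(z^{-1})$, since $W$ and $W'$ have no constant term.
\end{proof}

\subsection{Mutation}
The \emph{outer part} $I_\out$ of $I$ consists of its components along $1$, $[\cD]$ and the twisted sectors at $P_a,P_b$, together with the non-negative powers of $z$ in its component along $\pt$. We expand it in $q$ and $s=(s_m)_{m\in\sE}$. We define $I'_\out$ in the same way.

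\begin{prop}\label{prop:mut}
Each coefficient of $I_\out$ is a polynomial in the inner $t_m$, and $I_\out|_{q=0}$ does not depend on them. If $W$ is mutable then $I_\out=I'_\out$.
\end{prop}
\begin{proof}
Work equivariantly for the one-dimensional subtorus on which $D_3=n(D_1+D_2)$ for $\PP$, and $D_2+D_3=nD_1$ for $\PP'$. For a suitable parameter $\nu$, both caps then have tangent weights $(\nu/a,n\nu/a)$ at $P_a$ and $(-\nu/b,-n\nu/b)$ at $P_b$.

For $m=c_1b_1+c_3b_3$ put
\[
\ell(m)=q^{-c_3}\,G(\nu/a,c_1)\,G(n\nu/a,c_3)\,\one_{\{c_1\}b_1+\{c_3\}b_3},\qquad W_a=y^n\mu^{-a}+q/y .
\]
Since $G(0,-d)=1/(d!\,z^d)$ for $d\geq0$, and $G(0,c)=0$ for integers $c>0$, we have
\[
I|_{P_a}=z\,\ell\big(\re^{(W-W_a)/z}\big),\qquad I'|_{P_a}=z\,\ell\big(\re^{(W'-W_a)/z}\big).
\]
The power of $q$ in $\ell(\mu^iy^h)$ is $h+in/a$. It is positive for $\mu$, for $b_2$, and for every inner point. This proves the first two assertions for $I|_{P_a}$, and it allows us to expand in powers of $\mu$.

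The recursion for $G$ gives
\[
\ell\big(zy\partial_ym+m\,y\partial_yW_a\big)=\big(z(nc_1-c_3)+n(\nu/a-c_1z)-(n\nu/a-c_3z)\big)\,\ell(m)=0 .
\]
Thus $\ell(\re^{-W_a/z}\,\cdot\,)$ annihilates total $y\partial_y$-derivatives. Let $W_\tau=W'(\mu,(1+\tau\mu)y)$. Then
\[
\partial_\tau\re^{W_\tau/z}=y\partial_y\Big(\frac{\mu}{1+\tau\mu}\,\re^{W_\tau/z}\Big).
\]
Hence $\ell(\re^{(W_\tau-W_a)/z})$ is independent of $\tau$, and $I|_{P_a}=I'|_{P_a}$ for mutable $W$.

At $P_b$ we write $(1+\mu)y=\mu(1+\mu^{-1})y$. The substitution $y\mapsto\mu y$ identifies the cones $(b_1,b_2')$ and $(b_2,b_3)$, and the same argument applies with $\mu^{-1}$ in place of $\mu$. By localisation on $\cD$, the proposition holds for all components of $I_\out$ except the one along $\pt$.

By homogeneity, a term $z^j\,\pt$ with $j\geq0$ carries a negative power of $q$ when written in the variables $t_m$. Terms with a negative power of $q$ vanish at the origin. For $\PP$ this holds because the restriction requires $c_3\le0$. For $\PP'$ it requires $c_1\le0$, and then $c_2+c_3=nc_1-h\le0$. The integrals of these terms are therefore computed by localisation at $P_a$ and $P_b$ alone. Their non-equivariant limits are the coefficients of $\pt$.
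\end{proof}

\subsection{Recovering the cap polynomial}

\begin{prop}\label{prop:recover}
There is a polynomial map $\Psi$, depending on finitely many coefficients, with the following properties.
\begin{enumerate}
\item $\cA'=\Psi(I'_\out)$.
\item Suppose the inner $t_m$ are series without constant term in $x$ and $(t_m)_{m\in\sE}$, such that $I$ has $\sH_1$-coordinate $x$ and satisfies \eqref{eq:tree}. Then $\cA(x)=\Psi(I_\out)$.
\end{enumerate}
\end{prop}
\begin{proof}
Degenerate each cap to the normal cone of $\cD$, and move the insertions from $H_\out$ to the far section of $\PP(N\oplus\cO)$. As in Corollary~\ref{cor:univ}, there is a universal series $\Phi$ with
\[
F^\Delta_{0,\PP}=\Phi(\cA(x);\bt),\qquad F_{0,\PP'}=\Phi(\cA';\bt).
\]
Write $\cA=\sum_K\cA_K$ according to the total contact order. Since $\cD^2>0$,
\begin{equation}\label{eq:tri}
[q^K]\,\Phi(\cA;\bt)=\cA_K(\varphi(\bt))+\big(\text{terms involving only }\cA_{K'},\ K'<K\big).
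\end{equation}
Up to a non-zero weight, $\varphi_m(\bt)$ is the series of genus-zero fibre class invariants of $\PP(N\oplus\cO)$ with a single end, dual to $m$.

For $m\in\sE$ let $\gamma_m$ be $\one_{\{m\}}$ if the end is twisted, and $\pt$ otherwise. Let $\tau_m$ be the coordinate of $\bt$ along $\gamma_m\psi^{\lceil k(m)\rceil-1}$. Dimension and monodromy give $\varphi(0)=0$, and show that the matrix $(\partial\varphi_m/\partial\tau_{m'})(0)$ is diagonal.

Its diagonal entries are one-point invariants of a fibre, $\PP^1$ or a cyclic quotient of $\PP^1$, with total ramification at the relative point. They are non-zero \cite{HLR,CDH}. Indeed, raising the order of vanishing at the interior marking to $k(m)$, one step at a time, cuts the moduli space by positive multiples of $\psi$. There are no boundary corrections, because the source is a tree with one relative marking. What remains is the cover totally ramified at both points.

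By Proposition~\ref{prop:mut}, $\bt|_{q=0}$ and $\bt'|_{q=0}$ are the same series $\bt_0(s)$, independent of $x$. By the definition of $[m]$, its linear part is the sum over $m$ of non-zero multiples of $s_m\gamma_mz^{\lceil k(m)\rceil-1}$. Hence $s\mapsto\varphi(\bt_0(s))$ is a formal change of coordinates, and the matrix $(\partial\varphi_m/\partial\tau_{m'})(\bt_0(s))$ is invertible.

By Theorem~\ref{thm:mirror} and \eqref{eq:tree}, $I_\out$ records the point $\bt$ and the derivatives $\partial\Phi/\partial\tau_m$ at $(\cA(x);\bt)$. Likewise $I'_\out$ records $\bt'$ and the derivatives at $(\cA';\bt')$. By \eqref{eq:tri}, the coefficient of $q^K$ in these derivatives determines $\rd\cA_K$, polynomially in the recorded data and the lower $\cA_{K'}$. Induction on $K$ defines $\Psi$.
\end{proof}

\section{Twisted periods and the $\hG$-class}\label{sec:periods}

\subsection{The orbifold point}
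We now compute the components of $I$ in $\sH$. In this section $m=c_1b_1+c_2b_2$, with $c_1,c_2\in\Q$ of any sign, and $\bar m=\{c_1\}b_1+\{c_2\}b_2$. At $z=-1$ these components are
\begin{equation}\label{eq:local}
-\ell_0\big(\re^{-W+y^n(\mu^{-a}+\mu^b)}\big),\qquad
\ell_0(m)=\frac{\Gamma(c_1)\Gamma(c_2)}{\Gamma(\{c_1\})\Gamma(\{c_2\})}\,\one_{\bar m},
\end{equation}
where terms with $\bar m=0$ are dropped.

By homogeneity, $x$ depends only on $P$. It is given by the same series as the mirror map of the $A_{n-1}$ orbifold, which is inverted in \cite[\S6]{CCIT1}. If $x_l$ is the coordinate along the sector of age one with $c_2=l/n$, then the zeros of $P$ satisfy
\begin{equation}\label{eq:roots}
\log\kappa_j=\frac{\pi\ri(2j-1)}{n}+\frac1n\sum_{l=1}^{n-1}\re^{\pi\ri(2j-1)l/n}\,x_l,\qquad 1\le j\le n .
\end{equation}
By Fourier inversion, all $\log\kappa_j$ equal $\pi\ri$ exactly when $x_l=\pi/\sin(\pi l/n)$ for all $l$. This is the point $x=\hG_1$, where $P=(1+\mu)^n$.

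Fix $0<h<n$ and put $f=h/n$. Let $V_h(x)$ be the cohomology of multivalued $1$-forms on $\C^\times\setminus\{\kappa_j\}$ with the monodromy of $\lambda^{-f}$. All local monodromies are non-trivial, because $a$ and $b$ are prime to $n$. We use the following facts from \cite[\S2]{DM}.
\begin{itemize}
\item Where the $\kappa_j$ are distinct, the $V_h(x)$ form a flat bundle of rank $n$.
\item This bundle has a flat non-degenerate Hermitian form $\langle\alpha,\beta\rangle=\frac\ri2\int\alpha\wedge\bar\beta$, computed on compactly supported or on square-integrable holomorphic representatives.
\item The square-integrable holomorphic forms inject as a maximal positive subspace $F_h(x)$.
\end{itemize}
A basis of $F_h(x)$ is given by $\mu^i\lambda^{-f}\,\rd\log\mu$, with $(i,h)$ inner.

Let $\rho$ denote regularised integration over $(0,\infty)$. At $x=0$, for $m$ with $c_1+c_2\in f+\Z_{\geq0}$, put
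\[
\omega_m=\Gamma(c_1+c_2)\,\frac{\mu^{nc_2}}{(1+\mu^n)^{c_1+c_2}}\,\frac{\rd\mu}{\mu},\qquad\text{so that}\qquad\rho(\omega_m)=\frac1n\,\Gamma(c_1)\Gamma(c_2).
\]
Rotation of $\mu$ by $2\pi/n$ acts on $\omega_m$ by $\re^{2\pi\ri c_2}$. These eigenvalues are distinct for the $n$ sectors of age $f$ or $1+f$. The map $\one_{\bar m}\mapsto[\omega_{\bar m}]$ therefore identifies $\sH_f\oplus\sH_{1+f}$ with $V_h(0)$, and the sectors form an orthogonal basis. Under this identification
\[
[\omega_m]=\ell_0(m),\qquad \sH_f=F_h(0),\qquad \rho=n\,(\hG,\cdot\,),
\]
and $\sH_{1+f}$ is negative definite. We extend the identification to $V_h(x)$ by parallel transport.

Let $v_{1+f}$ be the $\sH_{1+f}$-component of the coefficient of $z^{-1}$ in $I$. Take the part of \eqref{eq:local} of degree $1-f$ in the $t_m$, and sum the binomial series in the coefficients of $P$. This gives
\begin{equation}\label{eq:eta}
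u_f-v_{1+f}=[\eta_h],\qquad
\eta_h=\sum_{r\geq1}\frac{(-1)^{r-1}\,\Gamma(r-1+f)}{r!}\sum\frac{\lambda_{h_1}\cdots\lambda_{h_r}}{\lambda^{\,r-1+f}}\,\frac{\rd\mu}{\mu}\,.
\end{equation}
The inner sum runs over $0<h_1,\dots,h_r<n$ with $\sum(n-h_i)=n-h$.

\subsection{The polarisation}

\begin{prop}\label{prop:gamma}
The vector $e_h=\hG_f-\hG_{1+f}$ satisfies
\[
\langle\,\cdot\,,e_h\rangle=\frac{\pi^2}{\sin\pi f}\,\rho,\qquad \langle e_h,e_h\rangle=0 .
\]
In particular $\sigma_f=\sigma_{1+f}=\sigma_{1-f}$.
\end{prop}
\begin{proof}
For $0<c_1,c_2<1$ we have
\[
\langle\omega_m,\omega_m\rangle=n\,\rho(\omega_m)^2\,\frac{\sin\pi c_1\,\sin\pi c_2}{\sin\pi(c_1+c_2)}\,.
\]
For $c_1+c_2<1$ this is the complex Beta integral. The other case follows by complex conjugation, which replaces $c_j$ by $1-c_j$ and changes the sign of the form. By the reflection formula,
\[
\frac{\rho(\omega_m)}{\langle\omega_m,\omega_m\rangle}=\frac{\sin\pi(c_1+c_2)}{\pi^2}\,\Gamma(1-c_1)\Gamma(1-c_2),
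\]
which is the first identity.

Let $\Sigma$ be a simple loop in $\C\setminus[0,\infty)$ enclosing all the $\kappa_j$. Since $nf\in\Z$, the monodromy along $\Sigma$ is trivial. Deforming $\Sigma$ onto the slit shows that $\int_\Sigma$ is a non-zero multiple of $\rho$, the factor being $\re^{2\pi\ri af}-1$ up to a phase. Thus $e_h$ is proportional to the Poincar\'e dual of $\Sigma$, which has self-intersection zero. Finally, $0=\rho(e_h)=n(\sigma_f-\sigma_{1+f})$, and $\sigma_{1+f}=\sigma_{1-f}$ by definition.
\end{proof}

By Theorem~\ref{thm:mirror}, $\partial_{\hG_{1-f}}F_0=(\hG,v_{1+f})$. So \eqref{eq:tree} is equivalent to the system
\begin{equation}\label{eq:frame}
[\eta_h]\in\sU_h\quad(0<h<n),\qquad \sU_h=\C e_h\oplus(\sH_{1+f}\cap\ker\rho).
\end{equation}

\begin{prop}\label{prop:solve}
The system \eqref{eq:frame} determines the inner coefficients of $\lambda_1,\dots,\lambda_{n-1}$ uniquely. They are polynomials without constant term in $(t_m)_{m\in\sE}$. The coefficients of these polynomials are holomorphic near $x=0$, and continue along every path on which the $\kappa_j$ stay distinct.
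\end{prop}
\begin{proof}
By Proposition~\ref{prop:gamma}, the flat subspace $\sU_h$ has dimension $n-h$ and is negative semi-definite. It is therefore complementary to $F_h(x)$ for every such $x$. The form $\eta_h$ equals $\Gamma(f)\lambda_h\lambda^{-f}\,\rd\log\mu$ plus terms involving only $\lambda_{h'}$ with $h'>h$. Varying the inner coefficients of $\lambda_h$ translates $[\eta_h]$ by an arbitrary element of $F_h(x)$. We conclude by descending induction on $h$.
\end{proof}

\subsection{The collision point}
Put $x=(1-\delta)\hG_1$ and $\mu=-\re^{\delta\xi}$. By \eqref{eq:roots}, the zeros of $P$ lie at the points $\xi_j=\pi\ri(2j-1-n)/n$, which do not depend on $\delta$. For $0<\delta\leq1$ the $\kappa_j$ are distinct and avoid $[0,\infty)$, so $\rho$ is flat along this segment.

For $0<\delta<1/2$ the disc $B=\{|\xi|\le2\pi\}$ embeds in the slit plane. Let $B^\circ=B\setminus\{\xi_j\}$ and $p(\xi)=\prod_j(\xi-\xi_j)$. On $B$, the quotient $\delta^{-n}\lambda/p$ is a unit, holomorphic in $(\delta,\xi)$ up to $\delta=0$. Restriction to $B^\circ$ commutes with parallel transport. So the image $\bar\sU_h$ of $\sU_h$ in the twisted cohomology of $B^\circ$ is independent of $\delta$.

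\begin{lem}\label{lem:trans}
If $\phi$ is a polynomial of degree less than $h$ and $[\phi\,p^{-f}\rd\xi]\in\bar\sU_h$, then $\phi=0$.
\end{lem}
\begin{proof}
Let $\alpha=\phi\,p^{-f}\rd\xi$ be cohomologous on $B^\circ$ to $w\in\sU_h$. Since $\rho(w)=0$, their common period over $\partial B$ vanishes. Thus $\alpha$ has no residue at infinity, so $\deg\phi\le h-2$. Then $\alpha$ is regular at infinity, square-integrable on the $\xi$-sphere, and exact outside $B$.

The restriction of $w$ to the complement of $B$ in $\C^\times$ also extends over $B$, because its period vanishes. The extension is a class on $\C^\times$ with monodromy $\re^{2\pi\ri af}\neq1$, so it is zero.

Hence $\alpha$ and $w$, each on its own curve, have representatives with compact support in the interior of $B^\circ$. These differ by an exact form on $B^\circ$. Stokes' theorem gives $\frac\ri2\int\alpha\wedge\bar\alpha=\langle w,w\rangle\le0$, so $\alpha=0$.
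\end{proof}

\begin{prop}\label{prop:limit}
The solution of \eqref{eq:frame} extends holomorphically to $\delta=0$, where $\lambda_h=\lambda_h^{\rm mut}$ for all $h$.
\end{prop}
\begin{proof}
There is nothing to prove for $h=0,n$. For $0<h<n$, parametrise the inner coefficients by
\[
\lambda_h=\lambda_h^{\rm mut}+\mu^{-\lfloor af\rfloor}\sum_{i=0}^{h-1}a_{h,i}\,\delta^{h-i}(1+\mu)^i .
\]
Since $1+\mu=-\delta\xi+O(\delta^2)$, the function $\delta^{-h}\lambda_h$ is holomorphic in $(\delta,\xi)$ at $\delta=0$. Each fraction in \eqref{eq:eta} is unchanged when every $\lambda_{h'}$, including $\lambda_n$, is replaced by $\delta^{-h'}\lambda_{h'}$. Also $\rd\log\mu=\delta\,\rd\xi$. So the periods of $\delta^{-1}\eta_h$ on $B^\circ$ are holomorphic at $\delta=0$, and polynomial in the $a_{h',i}$ with $h'\geq h$.

Restricting \eqref{eq:frame} to $B^\circ$ gives $[\delta^{-1}\eta_h]=0$ modulo $\bar\sU_h$. This is an inhomogeneous linear system for $a_{h,0},\dots,a_{h,h-1}$. At $\delta=0$ its columns are non-zero multiples of the classes $[\xi^ip^{-f}\rd\xi]$, which are independent modulo $\bar\sU_h$ by Lemma~\ref{lem:trans}. By descending induction on $h$, all $a_{h,i}$ are holomorphic at $\delta=0$. Therefore $\lambda_h=\lambda_h^{\rm mut}+O(\delta)$.
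\end{proof}

\section{The higher-genus correspondence}\label{sec:main}

\begin{thm}\label{thm:main}
Let $Y$ be the general fibre of a projective deformation of $X$ which is a $\Q$-Gorenstein smoothing at a set $S$ of Wahl points and is locally trivial elsewhere. Fix $g$, $\beta$ and insertions as in Corollary~\ref{cor:univ}. Restrict the corresponding coefficient of $\log\sZ_\cX^\Delta$ to the line $x_s=\vartheta\,\hG_{1,s}$, $s\in S$. It converges near $\vartheta=0$ and extends holomorphically to a neighbourhood of $[0,1]$. Its value at $\vartheta=1$ is the corresponding coefficient of $\log\sZ_\cY$.
\end{thm}
\begin{proof}
Fix a point of $S$. Choose $P$ by \eqref{eq:roots} and the other inner coefficients by Proposition~\ref{prop:solve}. Then $\cA(x)=\Psi(I_\out)$ by Proposition~\ref{prop:recover}.

By Propositions~\ref{prop:mut}, \ref{prop:solve} and~\ref{prop:limit}, each coefficient of $I_\out$ is holomorphic in $\vartheta$ near $[0,1]$. At $\vartheta=1$ the Laurent polynomial $W$ is mutable, so $I_\out=I'_\out$. Hence $\cA(\vartheta\hG_1)$ is holomorphic near $[0,1]$, with value $\Psi(I'_\out)=\cA'$ at $\vartheta=1$. Now apply Corollary~\ref{cor:univ}.
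\end{proof}

\begin{thm}\label{thm:fg}
Let $X$ be a projective surface with quotient singularities, and let $S$ be any set of Wahl points of $X$. Fix $g$, $\beta$, and descendents of classes of positive degree with no component in the twisted sectors at $S$. Assume that $\beta\neq0$ or that there is at least one insertion.

Then the corresponding coefficient of $\log\sZ_\cX(\bt+x)$ is a polynomial in finitely many functions of the $x_s$, which depend only on the singularity types. These functions are rational in the coefficients of $P$ and in periods of the forms $\mu^i\lambda^{-j/n}\,\rd\log\mu$. They continue holomorphically along every path on which the zeros of $P$ stay distinct.
\end{thm}
\begin{proof}
Repeat the argument with $\Delta$ replaced by $0$, using only the degeneration of $\cX$, which needs no smoothing. Equation \eqref{eq:tree} becomes $u=0$, so $\sU_h$ is replaced by the negative definite subspace $\sH_{1+f}$. Propositions~\ref{prop:cap}, \ref{prop:recover} and~\ref{prop:solve} hold with the same proofs. The required functions are the coefficients of the resulting polynomials $\cA(x)$. They are rational in the stated quantities by Cramer's rule.
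\end{proof}

\begin{cor}\label{cor:markov}
Let $n_1,n_2,n_3$ be positive integers with $n_1^2+n_2^2+n_3^2=3n_1n_2n_3$, and let $\cX=\PP(n_1^2,n_2^2,n_3^2)$. Then the invariants of $\PP^2$ of all genera, with descendents of the line and point classes, are the values at $x_s=\hG_{1,s}$ of the corresponding coefficients of $\log\sZ^\Delta_\cX$.
\end{cor}
\begin{proof}
The singularities of this surface are Wahl singularities, and it has a projective $\Q$-Gorenstein smoothing to $\PP^2$ \cite{HP}.
\end{proof}

\begin{ex}
Let $\cX=\PP(1,1,4)$. Here $\lambda=\mu^{-1}+2\sin(x/2)+\mu$, and $\hG_1$ is the point $x=\pi$. If $u$ is the coordinate along the sector of age $1/2$, then
\[
\Delta=\frac{4\,\Gamma(3/4)^2}{\Gamma(1/4)^2}\,\partial_u^2 .
\]
Take $\lambda_1=sq\mu^{-1}+c$ and $\lambda_0=0$. Then $\bt=s\,\pt+O(s^2)$, the coefficient of $z^{-1}$ along the unit is $cq$, and \eqref{eq:frame} reads $\rho(\lambda_1\lambda^{-1/2}\,\rd\log\mu)=0$. So the transformed count of lines through two points is
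\[
\langle\pt,\pt\rangle^\Delta(x)=-\frac{\rho\big(\mu^{-1}\lambda^{-1/2}\,\rd\log\mu\big)}{\rho\big(\lambda^{-1/2}\,\rd\log\mu\big)}\,,
\]
a ratio of elliptic integrals. At $x=0$ it equals $4\Gamma(3/4)^2/\Gamma(1/4)^2$, the contribution of two rulings joined by one edge. At $x=\pi$ the sum of the two integrands is the exact form $\mu^{-1/2}\,\rd\log\mu$. The ratio is then $1$, the number of lines through two points of $\PP^2$.
\end{ex}

\begin{thebibliography}{99}

\bibitem{AB} D.~Abramovich and A.~Bertram, The formula $12=10+2\times1$ and its generalizations: counting rational curves on $\mathbf F_2$, \emph{Contemp. Math.} 276 (2001).

\bibitem{AF} D.~Abramovich and B.~Fantechi, Orbifold techniques in degeneration formulas, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 16 (2016).

\bibitem{ABK} M.~Aganagic, V.~Bouchard and A.~Klemm, Topological strings and (almost) modular forms, \emph{Comm. Math. Phys.} 277 (2008).

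\bibitem{ACC} M.~Akhtar, T.~Coates, A.~Corti, L.~Heuberger, A.~Kasprzyk, A.~Oneto, A.~Petracci, T.~Prince and K.~Tveiten, Mirror symmetry and the classification of orbifold del Pezzo surfaces, \emph{Proc. Amer. Math. Soc.} 144 (2016).

\bibitem{ACGK} M.~Akhtar, T.~Coates, S.~Galkin and A.~Kasprzyk, Minkowski polynomials and mutations, \emph{SIGMA} 8 (2012).

\bibitem{BC} K.~Behnke and J.~A.~Christophersen, M-resolutions and deformations of quotient singularities, \emph{Amer. J. Math.} 116 (1994).

\bibitem{BCR} A.~Brini, R.~Cavalieri and D.~Ross, Crepant resolutions and open strings, \emph{J. Reine Angew. Math.} 755 (2019).

\bibitem{BM} A.~Brini and J.~Ma, Integral and higher-genus quantum McKay correspondence in type D, arXiv:2610.22359.

\bibitem{BG} J.~Bryan and T.~Graber, The crepant resolution conjecture, \emph{Proc. Sympos. Pure Math.} 80 (2009).

\bibitem{CDH} B.~Chen, C.-Y.~Du and J.~Hu, Weighted-blowup correspondence of orbifold Gromov--Witten invariants and applications, \emph{Math. Ann.} 374 (2019).

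\bibitem{CCIT1} T.~Coates, A.~Corti, H.~Iritani and H.-H.~Tseng, Computing genus-zero twisted Gromov--Witten invariants, \emph{Duke Math. J.} 147 (2009).

\bibitem{CCIT2} T.~Coates, A.~Corti, H.~Iritani and H.-H.~Tseng, A mirror theorem for toric stacks, \emph{Compos. Math.} 151 (2015).

\bibitem{CI} T.~Coates and H.~Iritani, Gromov--Witten invariants of local $\PP^2$ and modular forms, \emph{Kyoto J. Math.} 61 (2021).

\bibitem{DM} P.~Deligne and G.~D.~Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, \emph{Publ. Math. IH\'ES} 63 (1986).

\bibitem{FS} R.~Fintushel and R.~Stern, Rational blowdowns of smooth 4-manifolds, \emph{J. Differential Geom.} 46 (1997).

\bibitem{Ha} P.~Hacking, Exceptional bundles associated to degenerations of surfaces, \emph{Duke Math. J.} 162 (2013).

\bibitem{HP} P.~Hacking and Y.~Prokhorov, Smoothable del Pezzo surfaces with quotient singularities, \emph{Compos. Math.} 146 (2010).

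\bibitem{HLR} J.~Hu, T.-J.~Li and Y.~Ruan, Birational cobordism invariance of uniruled symplectic manifolds, \emph{Invent. Math.} 172 (2008).

\bibitem{Hu} X.~Hu, The quantum McKay correspondence for singularities of type D, arXiv:1207.4545.

\bibitem{Il} N.~Ilten, Mutations of Laurent polynomials and flat families with toric fibers, \emph{SIGMA} 8 (2012).

\bibitem{Ir} H.~Iritani, An integral structure in quantum cohomology and mirror symmetry for toric orbifolds, \emph{Adv. Math.} 222 (2009).

\bibitem{IX} H.~Iritani and J.~Xiao, Extremal transition and quantum cohomology: examples of toric degeneration, \emph{Kyoto J. Math.} 56 (2016).

\bibitem{KSB} J.~Koll\'ar and N.~I.~Shepherd-Barron, Threefolds and deformations of surface singularities, \emph{Invent. Math.} 91 (1988).

\bibitem{LR} A.-M.~Li and Y.~Ruan, Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds, \emph{Invent. Math.} 145 (2001).

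\bibitem{MP} D.~Maulik and R.~Pandharipande, A topological view of Gromov--Witten theory, \emph{Topology} 45 (2006).

\bibitem{OP} A.~Oneto and A.~Petracci, On the quantum periods of del Pezzo surfaces with $\frac13(1,1)$ singularities, \emph{Adv. Geom.} 18 (2018).

\bibitem{Pa} J.~Park, Seiberg--Witten invariants of generalised rational blow-downs, \emph{Bull. Austral. Math. Soc.} 56 (1997).

\end{thebibliography}

\end{document}
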